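# Rational curves decide the stabilized embedding problem for toric surfaces and polydisks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to arbitrarily small rescaling, when $X_\Omega\times\mathbb C^N$ embeds symplectically into $M\times\mathbb C^N$. Here $X_\Omega$ is any four-dimensional ellipsoid or concave toric domain. The target $M$ is any polydisk or any closed rational surface with $c_1\cdot[\omega]>0$, in particular any smooth toric surface. Rational curves with one distinguished cusp are the only obstructions. The proof combines a new embedding construction with a duality theorem that produces an obstructing curve whenever the construction fails.

## 1. Introduction

For $\Omega\subset\mathbb R^2_{\ge0}$ put $X_\Omega=\{z\in\mathbb C^2:(\pi|z_1|^2,\pi|z_2|^2)\in\Omega\}$. Call $\Omega$ *concave* if it is the closure of a bounded nonempty set $\mathbb R^2_{\ge0}\setminus\Gamma$, where $\Gamma\subset\mathbb R^2_{\ge0}$ is closed and convex. Set
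$$[p,q]_\Omega=\min_{(x,y)\in\Gamma}(px+qy).$$
For the ellipsoid $E(a,b)$ this is $\min(pa,qb)$. For a symplectic four-manifold $X$ and $N\ge1$ define
$$s_N(X_\Omega,X)=\sup\{\lambda: X_{\lambda\Omega}\times\mathbb C^N\hookrightarrow X\times\mathbb C^N\},\qquad c^N_X(a)=1/s_N(E(a,1),X).$$
Computing these numbers is the *stabilized embedding problem*. It is the main application of Siegel's rational SFT capacities, which Chaidez and Wormleighton [CW] estimate using rational curves in toric surfaces. The underlying question is whether rational curves give all the obstructions.

### Previous results

McDuff and Siegel [MS2] computed $c_X^N$ for the ball and for monotone del Pezzo surfaces of degree at least 6, building on work of Hind, Kerman, Cristofaro-Gardiner and McDuff. Their embeddings are either four-dimensional or come from Hind's folding [Hi], which refines a construction of Guth [Gu]. In degree at most 5 they obtain lower bounds, but the matching embeddings were missing.

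Cristofaro-Gardiner, Hind and Siegel [CGHS] computed $c^N_{P(1,b)}$ at odd integers $a\ge2b-1$, and on some intervals where it equals the four-dimensional function. They have similar results for $E(1,b)$ with $b$ an integer. For $1\le b\le2$ they prove $c^N_{E(1,b)}(a)\le\frac{b+2}{b}\cdot\frac a{a+1}$.

To my knowledge, the full function was not known for any non-monotone rational surface or for any polydisk other than the cube.

### New results

Let $M$ be a smooth rational projective surface with an irreducible anticanonical curve $D$ having a node $o$. Choose coordinates at $o$ with $D=\{z_1z_2=0\}$. Following [MS2], an irreducible rational curve $C$ is *well-placed of type $(p,q)$* if it meets $D$ only at $o$, has one branch there, and $z_1,z_2$ have orders $p,q$ on that branch. We always require $\gcd(p,q)=1$. Note that $c_1(C)=p+q$.

Call a concave $\Omega$ *Delzant* if $\Gamma$ is a polygon whose primitive inward normals $v_0=(1,0),v_1,\dots,v_k,v_{k+1}=(0,1)$ form a smooth fan, with $k\ge2$. The fan defines an iterated blowup $\pi:Y\to M$ over $o$, with exceptional curves $E_1,\dots,E_k$. Let $\widetilde D$ be the strict transform of $D$, and put
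$$h_i=[v_i]_\Omega,\qquad \alpha(\omega,\Omega)=\pi^*[\omega]-\sum h_iE_i .$$

**Theorem A.** Let $\omega$ be a Kähler form on $M$, and let $Z\subset M$ be a normal crossing curve, possibly empty, with $o\notin Z$. For every concave $\Omega$ and every $N\ge1$,
$$s_N(X_\Omega,M\setminus Z)=s_N(X_\Omega,M)=\inf_{C\text{ well-placed}}\frac{\omega(C)}{[p,q]_\Omega}.$$
If $\Omega$ is Delzant, this number is the supremum of those $\lambda$ for which $\alpha(\omega,\lambda\Omega)$ is big and has positive degree on every irreducible curve other than $\widetilde D$.

So the stabilized problem is governed by the Nakai–Moishezon criterion, with one curve omitted and the volume inequality weakened to bigness. In particular the answer does not depend on $N$.

**Corollary B.** Theorem A computes $s_N(X_\Omega,X)$ for all concave $\Omega$ when $X$ is:

1. a closed rational symplectic four-manifold with $c_1\cdot[\omega]>0$, for example any closed toric four-manifold;
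2. a convex toric domain whose moment polygon is Delzant, with all edges of self-intersection at least $-2$, for example any polydisk.

**Corollary C.**

1. Let $b\ge1$ be real, let $j\ge\max(3,b)$ be an integer, and let $2j+\frac1{2j-4}\le a\le 2j+2$. With $m=\min(a,2j+1)$,
$$c^N_{P(1,b)}(a)=\max\left\{\frac m{b+j},\ \frac{2(j-1)a}{(j-b)(a+1)+2(b-1)m}\right\}.$$
2. Let $X$ be a del Pezzo surface with $[\omega]=c_1$. Then $c_X^N(a)=\frac a{a+1}$ for all $a\ge1$ in degree at most 4, and for $a\ge\frac{3+\sqrt5}2$ in degree 5.

Our last result concerns an arbitrary strongly convex $\Omega$ in the sense of [CW], that is, a compact, convex, downward closed region. Let $h$ be its support function and put
$$\mathfrak l(\Omega)=\inf_{w\in\mathbb Z^2_{\ge0}\setminus0}\frac{h(w)}{1+w_1+w_2}.$$
In [CW], $\mathfrak l/2$ is the growth rate of the RSFT capacities, and the authors ask whether it is a known capacity. We show that it is a stabilized embedding capacity.

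**Theorem D.** For strongly convex $\Omega$,
$$s_N(E(a,1),X_\Omega)\ge\tfrac{a+1}a\,\mathfrak l(\Omega),\qquad \lim_{a\to\infty}s_N(E(a,1),X_\Omega)=\mathfrak l(\Omega).$$
For $1\le b\le2$ and $a\ge\frac{7+3\sqrt5}2$ we have $c^N_{E(1,b)}(a)=\max(\frac3b,2)\cdot\frac a{a+1}$.

We do not determine the full function for a general ellipsoid target. The divisor at infinity can then contain curves of self-intersection below $-2$, which cannot coexist with an irreducible $D$.

## 2. Four lemmas

The first two lemmas are a variant of Guth's punctured torus construction [Gu].

**Lemma 2.1.** Let $\iota:W\to M$ be a symplectic immersion of codimension zero which is injective on each level set of a smooth function $f$. Let $Q\subset W$ be compact and invariant under the Hamiltonian flow $\phi^v$ of $f$. Then $\operatorname{int}Q\times\mathbb C$ embeds into $M\times\mathbb C$.

*Proof.* The pairs $x\ne x'$ in $Q$ with $\iota(x)=\iota(x')$ form a compact set. Hence $|f(x)-f(x')|>\delta$ on this set, for some $\delta>0$. The time-one flow of the Hamiltonian $vf(x)$ on $Q\times\mathbb R^2$ is
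$$(x,u,v)\mapsto(\phi^v(x),\,u\pm f(x),\,v).$$
Its composition with $\iota\times\mathrm{id}$ is injective on $\{0<u<\delta\}$. The strip $(0,\delta)\times\mathbb R$ is symplectomorphic to $\mathbb C$. ∎

**Lemma 2.2.** Let $\Sigma$ be a surface with an area form. Let $(-\delta,\delta)\times S^1\to\Sigma$ be an area-preserving collar of a nonseparating circle. There is an area-preserving immersion $j:[0,\infty)\times S^1\to\Sigma$ which agrees with the collar near $0\times S^1$ and is injective on each circle $s\times S^1$.

*Proof.* After shrinking $\delta$, extend the collar to a smooth embedding of $\{|u|<\delta\}\cup\{|\vartheta|<\delta\}\subset\mathbb R^2/\mathbb Z^2$. Choose a bump function $\kappa(\vartheta)$ supported in $|\vartheta|<\delta$ and equal to 1 near 0. Choose $G:[0,\infty)\to[0,\delta)$ with $G'>0$ and $G(s)=s$ near 0. Then
$$(s,\vartheta)\mapsto\big(\kappa(\vartheta)s+(1-\kappa(\vartheta))G(s),\ \vartheta\big)$$
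is an immersion of infinite area, injective on each circle. Reparametrize by action-angle coordinates for the function $s$. ∎

**Lemma 2.3.** Let $Z$ be a compact normal crossing curve in a complex surface $W$. Let $\omega_s$ be symplectic forms, positive on $Z$, with $\dot\omega_s=d\lambda_s$ and $\lambda_s$ supported in a fixed compact set. After changing $\lambda_s$ by exact forms supported near $Z$, the Moser flow is an isotopy of $W\setminus Z$.

*Proof.* First make $\lambda_s$ vanish at the crossings. Then subtract $dg_s$, where $g_s|_Z=0$ and $dg_s=\lambda_s$ on the symplectic normal bundle of $Z$. Near a crossing, separate the two branches by conical cutoffs. Then $g_s$ is smooth off the crossing and $dg_s=O(\text{distance})$. The Moser field is tangent to $Z$ and is $O(\text{distance})$ at the crossings, so no trajectory reaches $Z$ from outside. ∎

We write $dd^c=\frac i{2\pi}\partial\bar\partial$. Fix a smooth convex $\chi$ with $\chi(s)=\max(s,0)$ for $|s|\ge1$, and put $\mathsf M(f,g)=g+\chi(f-g)$. This regularized maximum preserves plurisubharmonicity with respect to any background form. We iterate it when there are more arguments. The next lemma is standard; compare [DP].

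**Lemma 2.4.** Let $R$ be a compact curve in a complex surface. Let $a$ be a closed real $(1,1)$-form with positive integral on each component of $R$. Then $a+dd^cg>0$ near $R$ for some smooth $g$.

*Proof.* Adding $dd^c$ of a cut-off multiple of $|z|^2$, assume that $a>0$ near $\operatorname{Sing}R$. On the normalization of each component, choose $g_0$ so that $a+dd^cg_0$ is an area form plus small positive point masses over $\operatorname{Sing}R$. For large $c$, the function $g=\mathsf M(g_0,-c)$ is constant near $\operatorname{Sing}R$, and $a+dd^cg$ is positive on $R$.

Extend $g$ smoothly, keeping it constant near $\operatorname{Sing}R$. Add a large multiple of $\operatorname{dist}(\cdot,R)^2$, cut off near $\operatorname{Sing}R$ where positivity already holds. ∎

## 3. The embedding construction

**Proposition 3.1.** Let $\Omega$ be Delzant. If $\alpha=\alpha(\omega,\Omega)$ is big and positive on every irreducible curve other than $\widetilde D$, then $s_1(X_\Omega,M\setminus Z)\ge1$.

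The plan is to supply the area that $\widetilde D$ lacks by inserting a long cylinder into $D$. The enlarged manifold contains the domain by a Kähler argument in the spirit of [MP]. We then cut the cylinder in the middle and wrap both halves around the torus obtained by smoothing the node.

*Proof.* Fix a small $\varepsilon>0$. Choose a Kähler form $\theta$ in the class $\varepsilon[\omega]$ which is flat near $o$ [MP]. After scaling coordinates, $\theta=dd^c|z|^2$ there.

Since $\alpha$ is big, it is represented by an effective $\mathbb R$-divisor $\Delta$ containing $\widetilde D$. Write $\pi_*\Delta=tD+H$, with $t>0$ and $D\not\subset H$. Also choose an effective $\mathbb R$-divisor $H'$ in the class $[\omega]$ with $o\notin H'$. As currents,
$$tD+H=\omega+dd^c\varphi,\qquad H'=\omega+dd^c\varphi'.$$
Choose $r$ so that the ball $|z|\le3r$ lies in the flat chart and misses $H'\cup Z$. Require also that, apart from $o$, it contains no point of $H\cap D$ and no singular point of $\operatorname{supp}H$.

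**Step 1. A one-holed torus.** Let $\kappa$ be a cutoff equal to 1 for $|z|\le r/4$ and 0 for $|z|\ge r/2$. Define $D_\tau$ by replacing the equation $z_1z_2=0$ with $z_1z_2=\tau\kappa$. For small $\tau_0>0$, the surface $D_{\tau_0}$ is a $\theta$-symplectic torus meeting $H\cup H'\cup Z$ in a finite set. The annulus
$$\mathcal A=\{r\le|z_1|\le2r,\ z_2=0\}$$
is nonseparating in it.

Thicken $\mathcal A$ and attach a band avoiding the finite set. This gives compact one-holed tori with $\mathcal A\subset\operatorname{int}\Sigma$ and $\Sigma\subset\operatorname{int}\Sigma^+$. Take a symplectic tubular neighbourhood $\Sigma^+\times\overline{\mathbb D}$, where $\mathbb D$ is a small disc with coordinate $\zeta$, on which $\theta=\theta_\Sigma+dd^c|\zeta|^2$. We arrange that it is given by $(z_1,z_2)$ over $\mathcal A$, misses $H\cup H'\cup Z$, and meets $D_{\tau_0}$ only in its zero section. Put
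$$K=\mathcal A\times\partial\mathbb D,\qquad W=M\setminus K.$$

Choose a nonnegative rotation-invariant 2-form $\eta$ of total area one, supported in $\operatorname{int}\mathcal A$ and positive on a closed subannulus $\mathcal A'$. Pull it back to $\mathcal A\times\mathbb D$ and extend by zero. The result is a smooth closed semipositive $(1,1)$-form on $W$.

**Step 2. A form which is standard along $\Sigma$.** For $C'\gg C\gg0$ put
$$\varphi_0=\mathsf M(\mathsf M(\varphi,\varphi'-C),-C'),\qquad\omega_0=\theta+\omega+dd^c\varphi_0 .$$
Then $\omega_0$ is a Kähler form, and $\varphi_0=\varphi$ near $K$.

On the ball and on $\Sigma^+\times\overline{\mathbb D}$ the outer maximum is inactive. There we write $\varphi-\varphi'=\log|\Phi|^2$, with $\Phi$ holomorphic off $D\cup H$ and locally defined up to constants of modulus one. Then
$$\omega_0=\theta+\Phi^*\sigma,$$
where $\sigma$ is a nonnegative rotation-invariant form on $\mathbb C$. It is supported in an annulus that shrinks to 0 as $C\to\infty$.

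We deform $\Phi$ twice. Since $(\Phi^*\sigma)^2=0$, the form remains symplectic as long as $\theta\wedge\Phi^*\sigma\ge0$. This holds if $|\bar\partial\Phi|\le|\partial\Phi|$ on the support of $\Phi^*\sigma$. A family $\Phi_s$ pulls $\sigma$ back to a closed form on the product with the parameter interval. Contracting with $\partial_s$ gives a primitive of the variation, supported where $\Phi_s$ varies.

*(a) Smooth the node.* Put $\Phi_\tau=\Phi\cdot(1-\tau\kappa/(z_1z_2))^t$ for $0\le\tau\le\tau_0$. This is holomorphic outside the shell $r/4\le|z|\le r/2$. For large $C$, the form $\Phi_\tau^*\sigma$ is supported very near $D_\tau\cup H$. In the shell near $D_\tau$,
$$d\log\Phi_\tau=t\,\frac{d(z_1z_2-\tau\kappa)}{z_1z_2-\tau\kappa}+O(1),$$
and the $(1,0)$-part dominates because $\tau_0$ is small. In the shell near $H$, the form $\bar\partial\log\Phi_\tau$ is bounded while $\partial\log\Phi_\tau$ has a pole. So the forms stay symplectic.

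*(b) Straighten along $\Sigma$.* Near $\Sigma^+$ write $\Phi_{\tau_0}=w^t$. Here $w$ is smooth, is defined up to constants of modulus one, and vanishes transversally and positively along $\Sigma^+$. Its fibre derivative has polar decomposition $e^{2\pi i\phi}S$, with $S$ positive symmetric. Both $S$ and the closed 1-form $\xi=d\phi$ are single-valued.

Choose a cutoff $\kappa'$ supported in $\operatorname{int}\Sigma^+$ and equal to 1 on $\Sigma$. Near the zero section replace $w$ by
$$w_s=(1-s\kappa')w+s\kappa'e^{2\pi i\phi}\zeta,\qquad0\le s\le1.$$
Each $w_s$ vanishes transversally and positively along $\Sigma^+$. So for large $C$ the resulting forms are symplectic and positive on the fibres $\mathbb D$, and they vary only near $\Sigma^+$.

Call the final form $\omega_*$, and put $\vartheta=\arg\zeta/2\pi$. On $\Sigma\times\mathbb D$ we have $\omega_*=\theta+db\wedge(d\vartheta+\xi)$, for a nondecreasing function $b(|\zeta|)$ vanishing near 0. With $y=|\zeta|^2+b$ and $\beta=db/dy$, this reads
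$$\omega_*=\theta_\Sigma+dy\wedge(d\vartheta+\beta(y)\xi).\tag{1}$$
The curve $Z$ is symplectic throughout. By Lemma 2.3,
$$(M\setminus Z,\omega_*)\cong(M\setminus Z,\omega_0)\cong(M\setminus Z,(1+\varepsilon)\omega).\tag{2}$$

**Step 3. A form containing the domain.** Let $g=\sum h_i\log\|s_{E_i}\|^2$, where $s_{E_i}$ are the defining sections and the norms are Hermitian. The form $\pi^*\omega+dd^cg$ extends from $Y\setminus\bigcup E_i$ to a smooth representative $a$ of $\alpha$. Near $o$,
$$g=\max_{\mathbf m}\log|z^{\mathbf m}|^2+O(1),$$
where $\mathbf m$ runs over the vertices of $\Gamma$. Also $\varphi\le g+O(1)$, because $a+dd^c(\varphi-g)=\Delta$ is effective.

For large $\Lambda_0$, the form $a+\Lambda_0\eta$ has positive integral on every component of $R=\operatorname{supp}\Delta\cup\bigcup E_i$. This is where the positivity hypothesis is used. Lemma 2.4 gives a smooth $g'$ with $a+\Lambda_0\eta+dd^cg'>0$ near $R$. For large $C_1$, the function
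$$\psi=\mathsf M(\varphi,\ g+g'-C_1)$$
is smooth on $M\setminus o$ and equals $\varphi$ outside a small neighbourhood of $\pi(R)$, in particular near $K$. It satisfies $\omega+\Lambda_0\eta+dd^c\psi\ge0$ and $\psi\le g+O(1)$.

To remove the pole, write $\omega=dd^c\varrho$ on the ball and put
$$F=\mathsf M\big((1-\varepsilon)\,\mathsf M_{\mathbf m}\log|z^{\mathbf m}|^2-C_2,\ -C_3\big).$$
Choose $C_2$ so large that $F-\varrho<\psi-1$ near $|z|=r/2$ for all large $C_3$. Since $g\to-\infty$ at $o$, we have $F-\varrho>\psi+1$ on some smaller ball $|z|\le r'$, independent of $C_3$. Finally take $C_3$ so large that the constant $-C_3$ is inactive near $|z|=r'$.

Let $\varphi_1=\mathsf M(\psi,F-\varrho)$ for $|z|\le r/2$, and $\varphi_1=\psi$ elsewhere. Then $\omega_1=\theta+\omega+dd^c\varphi_1$ is smooth, and $\omega_1+\Lambda_0\eta\ge\theta$ on $W$.

On $|z|\le r'$ the form $\omega_1=dd^c(|z|^2+F)$ is Kähler and $T^2$-invariant. So this ball is symplectomorphic to the toric domain over its moment image. The moment map is the gradient of the potential in the variables $\log|z_i|^2$. It sends 0 to 0 and the boundary sphere into $(1-\varepsilon)\Gamma$. Hence the ball contains a copy of $X_{(1-2\varepsilon)\Omega}$.

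**Step 4. Comparing the two forms.** Let $\omega^s$ be the linear path from $\omega_1$ to $\omega_0$, followed by deformations (a) and (b). Its variation has primitives $\lambda_s$ that vanish near $K$. For every $\Lambda\ge\Lambda_0$ the forms $\varpi_s=\omega^s+\Lambda\eta$ are symplectic on $W$. On the linear part they are Kähler. On the rest, $\omega^s$ is symplectic and $\omega^s\wedge\eta\ge0$. Apply Lemma 2.3 on $W$.

On $\mathcal A'\times\mathbb D$ the Moser field $X_s$ satisfies
$$dz_1(X_s)\,\varpi_s^2=\pm2\,dz_1\wedge\lambda_s\wedge\omega^s,\qquad\varpi_s^2=(\omega^s)^2+2\Lambda\,\omega^s\wedge\eta,$$
because $dz_1\wedge\eta=0$. The forms $\omega^s$ are uniformly positive on the fibres, so $dz_1(X_s)=O(1/\Lambda)$ there.

Let $\gamma$ be the middle circle of $\mathcal A'$. A trajectory in $W$ can enter $\mathcal A'\times\mathbb D$ only over $\partial\mathcal A'$. For large $\Lambda$, one that starts outside cannot reach $\gamma\times\mathbb D$. Therefore $X_{(1-2\varepsilon)\Omega}$ embeds into
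$$W'=W\setminus\big(Z\cup(\gamma\times\mathbb D)\big)\quad\text{with the form }\omega_*+\Lambda\eta .$$

**Step 5. Wrapping.** Let $\mathcal A_\pm$ be the components of $\mathcal A\setminus\gamma$. Lemma 2.2 gives area-preserving immersions
$$j_\pm:(\mathcal A_\pm,\theta_\Sigma+\Lambda\eta)\to(\Sigma,\theta_\Sigma).$$
They are injective on each circle $|z_1|=\text{const}$, and equal the inclusion near $\partial\mathcal A$. Write $j_\pm^*\xi-\xi=dg_\pm$, with $g_\pm=0$ near $\partial\mathcal A$. Define $\iota:W'\to M\setminus Z$ by
$$\iota(x,y,\vartheta)=\big(j_\pm(x),\ y,\ \vartheta-\beta(y)g_\pm(x)\big)$$
on $\mathcal A_\pm\times\mathbb D$, and as the inclusion elsewhere. By (1), $\iota^*\omega_*=\omega_*+\Lambda\eta$.

Let $f$ vanish outside $\mathcal A\times\mathbb D$ and over a thin closed collar of $\partial\mathcal A$. On the rest of $\mathcal A_\pm\times\mathbb D$ let it be a strictly monotone function of $|z_1|$, with sign $\pm$. On $\{f=0\}$ the map $\iota$ is the inclusion. Every other level set is a circle times $\mathbb D$, on which $\iota$ is also injective.

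The flow of $f$ preserves $|z_1|$. It also preserves $y$, the moment map of fibre rotation. So every compact subset of $W'$ lies in the interior of a compact invariant set. Lemma 2.1 and (2) give $s_1\ge(1-2\varepsilon)/(1+\varepsilon)$. Let $\varepsilon\to0$. ∎

## 4. Enough rational curves

We need one result from scattering theory. Let $m\ge2$, and let $a,b>0$ be coprime integers satisfying
$$m\ge3\text{ and }a^2+b^2<mab,\qquad\text{or}\qquad m=2\text{ and }a=b+1.\tag{3}$$
In the scattering diagram with initial functions $(1+tx)^m$ and $(1+ty)^m$, the coefficient of $(tx)^a(ty)^b$ on the ray $(a,b)$ is nonzero. See [GL, Theorem 1] and [GP, §1.4, §4.7]; the approach in [GP] uses work of Reineke.

**Lemma 4.1.** Under (3) there are coprime polynomials $P,Q$ of degrees $a,b$ with $P\mid Q^m-1$ and $Q\mid P^m-1$.

*Proof.* Blow up $m$ distinct points on each coordinate axis of $\mathbb C^2\subset\mathbb P(a,b,1)$, and delete the three torus-fixed points. By [GPS], as stated in [GP, §3], the coefficient above is a sum of genus zero relative invariants of this surface. The classes involved have degree one on the line at infinity and degree zero on the strict transforms of the axes. The moduli spaces are proper, and the invariants do not depend on the chosen points.

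Take the points to be the $m$-th roots of unity. Some stable map exists. None of its components lies in the boundary, whose components are now affine. So one component meets the line at infinity once and misses the strict transforms of the axes. Its normalization is a map $s\mapsto(P(s),Q(s))$ with the stated properties. ∎

Write $I(\omega,\Omega)=\inf\omega(C)/[p,q]_\Omega$, the infimum over well-placed curves.

**Proposition 4.2.** If $\Omega$ is Delzant and $I(\omega,\Omega)>1$, then $\alpha(\omega,\Omega)$ is big and positive on every irreducible curve other than $\widetilde D$.

*Proof.* The cycle $\partial Y=\widetilde D+\sum E_i$ is anticanonical. The strict transform of a well-placed curve satisfies
$$\alpha\cdot C=\omega(C)-[p,q]_\Omega,\qquad[p,q]_\Omega=\sum h_i\,E_i\cdot C.\tag{4}$$
Keep the fan fixed and vary $[\omega]$ and the $h_i$. The classes $\alpha$ with $I>1$ form an open convex set $\mathcal U\subset H^2(Y;\mathbb R)$. Scaling down the $h_i$ shows that $\mathcal U$ contains big classes.

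Every $\alpha\in\mathcal U$ is positive on every negative curve $C\ne\widetilde D$. Indeed, $\alpha\cdot E_i$ is the lattice length of an edge of $\Gamma$. If $C$ misses all the $E_i$, then $\alpha\cdot C=\omega(C)>0$. Otherwise adjunction shows that $C$ is a $(-1)$-curve meeting $\partial Y$ exactly once. It is then well-placed, and (4) applies.

A big class is positive on all curves with $C^2\ge0$. So it remains to show that every class in $\mathcal U$ is big.

Suppose not. A generic segment in $\mathcal U$ from a big class to a non-pseudoeffective class contains a class $\alpha$ on the boundary of the pseudoeffective cone. By genericity, $\alpha$ lies in no rational subspace of codimension two. Write $\rho=\rho(Y)\ge3$ for the Picard number.

**Claim.** There are a nonzero nef class $B$ and a connected curve $R\supset\widetilde D$ whose components form a basis of $B^\perp$, with $\alpha\in B^\perp$.

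Let $\alpha=P+\Delta$ be the Zariski decomposition, so $P^2=0$. Each connected part $\Delta'$ of $\Delta$ has $\alpha\cdot\Delta'=\Delta'^2<0$, and therefore contains $\widetilde D$. Thus $\Delta$ is connected or zero.

If $P=0$, genericity forces $\Delta$ to have $\rho-1$ components. Take $R=\operatorname{supp}\Delta$, and any nonzero nef $B$ with $B\cdot\alpha=0$.

If $P\ne0$, then $P\cdot\alpha=0<P\cdot\pi^*[\omega]$. Hence $P\cdot E_i>0$ for some $i$, and $K_Y\cdot P<0$. By the cone theorem, $P$ is orthogonal to an extremal curve. If that curve is a $(-1)$-curve, contract it and repeat. The Hodge index theorem then shows that $P$ is a multiple of the fibre class $B$ of a ruling. Genericity gives $\Delta\ne0$. Let $R$ be the fibre containing $\Delta$. Its components are independent, and their span contains $\alpha$, so by genericity it equals $B^\perp$. This proves the claim.

By the Hodge index theorem, the components of a connected curve in $B^\perp$ are independent, and they have negative squares if there are at least two. Each $E_i\not\subset R$ meets $R$, because $\alpha\cdot E_i>0$. Independence then gives $B\cdot E_i>0$. There is at least one such $E_i$, because $B\cdot\pi^*[\omega]>0$.

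If $R\not\subset\partial Y$, then some component of $R$ outside $\partial Y$ meets a component of $R$ inside $\partial Y$. By adjunction it is a $(-1)$-curve meeting $\partial Y$ once. Contract it and repeat. We obtain a surface $Y'$ with anticanonical cycle $\partial Y'$, in which the image $R'$ of $R$ is a subchain with $\rho(Y')-1$ components. The class $B$ descends. Every other component of $\partial Y'$ meets $R'$, so their number $\ell$ is 1 or 2.

By [GHK, Proposition 1.3], after blowing up corners of $\partial Y'$ we obtain a surface $\widehat Y$ which is a toric surface blown up at smooth boundary points. Counting Picard numbers shows that there are $3-\ell$ of these blowups. We write $D_u$ for the boundary component with primitive ray generator $u$.

**Case $\ell=2$.** The components outside $R'$ are some $E_i$ and $E_{i+1}$. There is one blown-up point, say on $D_u$. After more corner blowups, $-u$ is also a ray.

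The primitive character $e$ orthogonal to $u$ is a unit on $Y'\setminus\partial Y'$. Its divisor is orthogonal to $B$, and it is not supported on $R'$ by independence. So it has coefficients of opposite signs on $E_i$ and $E_{i+1}$. Thus $e$ is indeterminate at $E_i\cap E_{i+1}$, and one of $D_{\pm u}$ lies over that corner.

The fibre of $e$ through the blown-up point has two components. One meets the boundary only in $D_u$, and the other only in $D_{-u}$, each once and transversally. One of them therefore gives a well-placed curve whose strict transform in $Y$ misses $R$. It has $\alpha\cdot C=0$, contradicting (4) and $I>1$.

**Case $\ell=1$.** Let $E=D_v$ be the component outside $R'$. There are two blown-up points, on $D_{u_1}$ and $D_{u_2}$. The components of $\partial Y'$ are independent, so their complement has no nonconstant unit. Hence $m=|\det(u_1,u_2)|\ne0$.

Let $d_1,d_2\ge0$ be the degrees of $B$ on the two exceptional curves. The pushforward of $B$ to the toric surface is a nef class whose polygon has edges normal to $u_1,u_2,v$. Therefore
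$$d_1u_1+d_2u_2+(B\cdot E)\,v=0,\qquad0\le B^2=md_1d_2-d_1^2-d_2^2 .$$
It follows that $m\ge2$ and $d_1,d_2>0$. For large $n$ take $b=m^n$ and $a\equiv1\pmod m$ satisfying (3), with $a/b\to d_1/d_2$. In a basis with $u_1=(1,0)$ and $u_2=(c,m)$, the vector $au_1+bu_2=(a+cb,mb)$ is primitive.

Translate by the torus so that the two blown-up points are the identity points of their orbits. With $P,Q$ from Lemma 4.1, consider the curve
$$s\mapsto P(s)^{u_1}Q(s)^{u_2}=(PQ^c,Q^m).$$
The primitive characters orthogonal to $u_1$ and $u_2$ restrict to $Q^m$ and $P^m$. So the divisibility conditions say that the lift to $\widehat Y$ misses the boundary for finite $s$. At $s=\infty$ it has the primitive contact vector $-(au_1+bu_2)$, whose direction tends to that of $v$.

We obtain well-placed curves $C_n$ whose intersection numbers in $Y$ with the components of $R$ are $o(C_n\cdot E)$. Hence $\alpha\cdot C_n=o(C_n\cdot E)$. By (4), $\omega(C_n)/[p_n,q_n]_\Omega\to1$. This contradicts $I>1$. ∎

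## 5. The obstruction in every dimension

McDuff and Siegel [MS1] prove the next statement when $M\times\mathbb C^N$ is semipositive, in particular for $N=1$. We remove that hypothesis.

**Proposition 5.1.** Let $C$ be an irreducible rational curve in a rational Kähler surface $(M,\omega)$. Suppose that $C$ has a single branch at a point $o$, on which local coordinates $z_1,z_2$ have coprime orders $p,q$ with $p+q=c_1(C)$. If $E(h/p,h/q)\times\mathbb C^N$ embeds into $M\times\mathbb C^N$, then $h\le\omega(C)$.

*Proof.* We use two facts. They concern tame almost complex structures $J$ that are standard near $o$ and otherwise generic.

1. In real dimension $2n$, consider simple spheres of class $A$ with marked points mapped to $o$, at which the coordinates vanish to orders at least $\mathbf m_1,\dots,\mathbf m_r\in\mathbb Z^n_{\ge1}$. They form a regular moduli space of dimension $2\big(c_1(A)+n-3-\sum(|\mathbf m_j|-1)\big)$ [CM, §6], [MS1, §3].
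2. For $n=2$, $A=[C]$ and the single constraint $(p,q)$, this space is finite and its signed count is positive [MS1, Theorems B, E and Corollary F].

Put $A=[C]$, $n=N+2$ and $w=(p,q,1,\dots,1)$. The compact ellipsoid $\{\pi\sum w_i|z_i|^2\le h\}$ embeds into $X=M\times T^{2N}$ for a large flat torus. Let $\mathcal M(J)$ be the space in (1) for $X$, the class $A$ and the single constraint $w$.

**Counting near a product structure.** Let $J_0$ be generic on $M$. Then $\mathcal M(J_0\times i)$ is the space in (2). It is regular with the same signs, because the extra summand of the linearization is $\bar\partial$ on $\mathcal O(-1)^N$. All nonconstant $J_0$-spheres have $c_1>0$. By Gromov compactness, the same holds for $J$-spheres of area at most $\omega(A)$ when $J$ is near $J_0\times i$.

Consider a Gromov limit of curves in $\mathcal M(J_k)$, where $J_k\to J_0\times i$. It lies in $M\times0$. Take the maximal constant subtree containing the marked point, which may be just that point. Let $(p_j,q_j)$ be the orders of the nonconstant components attached to it. These components are distinct because the domain has genus zero. The argument principle for $z_1^q-cz_2^p$, with $c$ generic, gives
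$$\sum_j\min(p_j/p,\,q_j/q)\ge1;$$
this is the hidden constraint of [MS1]. Applying (1) to the underlying simple curve shows that the $j$-th component has $c_1\ge p_j+q_j$. Hence
$$p+q\ \ge\ \sum_j(p_j+q_j)\ \ge\ (p+q)\sum_j\min(p_j/p,\,q_j/q)\ \ge\ p+q.\tag{5}$$
Equality and coprimality leave exactly one nonconstant component, and it has orders $(p,q)$. As a cover it is totally ramified at that point, so its degree divides $p$ and $q$. Thus the limit lies in $\mathcal M(J_0\times i)$. It follows that $\mathcal M(J)$ has positive signed count for generic $J$ near $J_0\times i$. Fix such a $J$.

**Passing to a blowup.** Let $\widehat X$ be a projective toric resolution of the blowup of $X$ at $(o,0)$ with weights $w$, isomorphic to $X$ away from that point. Let $\mathcal E$ be the pullback of the weighted exceptional divisor. By (1), each curve in $\mathcal M(J)$ has exactly one branch at the point, with orders exactly $w$. Let $\widehat A$ be the class of its strict transform. Then $\mathcal E\cdot\widehat A=1$ and $c_1(\widehat A)=3-n$.

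Take any genus zero stable map of class $\widehat A$. The divisor $\mathcal E$ is nonpositive on components contracted in $X$. It meets a branch with orders $(p_j,q_j,\dots)$ with multiplicity at most $\min(p_j/p,q_j/q)$. Since $n\ge3$, fact (1) shows that every simple sphere in $X$ has $c_1\ge\sum(p_j+q_j)$, summed over all its branches at the point.

So (5) holds again, with branches counted with covering multiplicity. The noncontracted part is therefore a single element of $\mathcal M(J)$. The contracted part has class zero, so it is absent.

Let $E_w\subset\widehat X$ be the divisor of the ray $w$. Along a strict transform $\hat u$ of $u$, the bundle $\hat u^*T\widehat X(-\log E_w)$ is the sheaf of sections of $u^*TX$ vanishing to orders $w$. Thus the two linearized problems agree. Hence the ordinary genus zero Gromov–Witten invariant of $\widehat X$ in class $\widehat A$ is positive.

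This invariant is unchanged under symplectic deformation [FO]. Perform the toric blowup symplectically inside the embedded ellipsoid, cutting in direction $w$ at any level $h'<h$ and resolving by much smaller cuts. Shrinking the cuts deforms this manifold to $\widehat X$. So $\widehat A$ has positive area, that is, $\omega(C)-h'>0$. ∎

## 6. Proofs of Theorem A and the corollaries

**Proof of Theorem A.** Let $\Omega$ be Delzant, and let $\lambda_*$ be the supremum in the statement. The domain $X_\Omega$ contains $E(h/p,h/q)$ for $h=[p,q]_\Omega$. Propositions 3.1, 5.1 and 4.2 give
$$\lambda_*\le s_N(X_\Omega,M\setminus Z)\le s_N(X_\Omega,M)\le I(\omega,\Omega)\le\lambda_*.$$
The three middle quantities are monotone and homogeneous in $\Omega$. Every concave $\Omega$ lies between $\Omega'$ and $(1+\varepsilon)\Omega'$ for some Delzant $\Omega'$, so the general case follows. ∎

**Proof of Corollary B.** (1) For $S^2\times S^2$ take a nodal curve of bidegree $(2,2)$. Otherwise blow up very general smooth points of a nodal plane cubic. By adjunction and generality, every negative curve other than $D$ is a $(-1)$-curve.

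After a diffeomorphism, $\omega$ has the standard canonical class [LL]. Its class lies in the forward positive cone, is positive on $(-1)$-curves, and is positive on $D$ by hypothesis. So it is Kähler by Nakai–Moishezon. Cohomologous symplectic forms on a rational surface are symplectomorphic [Mc, LL]. For a toric manifold, $c_1\cdot[\omega]$ is the lattice perimeter of the polygon, which is positive.

(2) The interior of the domain is $M\setminus Z$. Here $M$ is a toric weak del Pezzo surface, of degree at least 3, and $Z$ consists of the toric curves other than the two axes. Blow up general points until the degree is 3. The anticanonical model is then a cubic surface with rational double points, and it contains finitely many lines. Its tangent plane section at a general point is an irreducible nodal cubic that misses the singular points. The image of this curve in $M$ is the required $D$. ∎

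**Proof of Corollary C.** (1) Take $M=\mathbb P^1\times\mathbb P^1$, with rulings $F,S$ of areas $\lambda,\lambda b$. The system $|S+jF|$ has dimension $2j+1$, so some member $C_j$ has contact at least $2j+1$ with the branch $z_2=0$ of $D$. It cannot contain $D$. Since $D$ is ample and $C_j\cdot D=2j+2$, it is irreducible and well-placed of type $(1,2j+1)$. For $E(a,1)$ it imposes the condition $\lambda(b+j)\ge m$.

Write $[\omega]=tD+cC_j$, where
$$t=\frac{\lambda(j-b)}{2(j-1)}\ge0,\qquad c=\frac{\lambda(b-1)}{j-1}\ge0,$$
and put $h_*=t(a+1)+cm$. We must show that the only further condition is $h_*\ge a$.

Any other well-placed curve $C$ satisfies
$$\omega(C)\ge t(p+q)+c\min\big(q,(2j+1)p\big)\ge\frac{h_*}a\min(pa,q).$$
By Theorem A the two conditions are sufficient.

For necessity we may assume that $a$ is rational, by continuity. Let $\nu$ be the monomial valuation with weights $(1,a)$. On the corresponding weighted blowup, normalize the exceptional divisor $\mathcal E$ so that $\pi^*G=\widetilde G+\nu(G)\mathcal E$. Then $\mathcal E^2=-1/a$. Put
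$$e=\frac{2m-a-1}{2(j-1)},\qquad B=\pi^*\Big(eS+\big(\tfrac{a+1}2-e\big)F\Big)-a\mathcal E .$$
Then $B\cdot\widetilde D=B\cdot\widetilde C_j=0$ and $B^2=e(a+1-2e)-a$.

We check that $B^2\ge0$. For $a\le2j+1$,
$$B^2=\frac{(j-2)a(a-2j)-j}{2(j-1)^2},$$
which is positive in the stated range. On $[2j+1,2j+2]$ the function $B^2$ is concave in $a$. At $a=2j+2$ it equals $\delta-2\delta^2>0$, where $\delta=1/(2j-2)$.

By the Hodge index theorem, $\pi^*[\omega]-h_*\mathcal E=t\widetilde D+c\widetilde C_j$ has negative semidefinite support, so it is not big. Since $\pi^*[\omega]$ is big, every effective $\mathbb R$-divisor in the class $[\omega]$ has $\nu\le h_*$. If $s_N(E(a,1),M)>1$, then Theorem A, applied to a slightly larger Delzant domain, gives such a divisor with $\nu\ge a$. Hence $h_*\ge a$.

(2) Here $\omega(C)=p+q\ge\frac{a+1}a\min(pa,q)$, so $c_X^N(a)\le\frac a{a+1}$. The matching lower bounds are [MS2, Theorem E and the remark following it]. ∎

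## 7. Proof of Theorem D

Write $\mathfrak l=\mathfrak l(\Omega)$, and use action-angle coordinates $\mathbf x=(x,y)$ and $(\vartheta_1,\vartheta_2)\in\mathbb R^2/\mathbb Z^2$. Consider the concave function
$$F(\mathbf x)=\inf_{v\in\mathbb Z^2\setminus0}\big(h(v)-\langle v,\mathbf x\rangle\big).$$
It vanishes on $\partial\Omega$. In the interior it is locally a minimum of finitely many terms. On the square $[0,\mathfrak l]^2\subset\Omega$, the terms with $v\ge0$ are at least $\mathfrak l$, and the others are at least $\min(x,y)$. So $F=\min(x,y)$ on this square.

Fix $t'<t<\mathfrak l$, and fix small $u_0,\varepsilon>0$. Let $G$ be a symmetric mollification of $F$ at a much smaller scale. Consider
$$\mathcal H=\{(\mathbf x,\sigma\nabla G(\mathbf x)):\ \varepsilon\le G(\mathbf x)\le t,\ 0\le\sigma\le1-\varepsilon\}\subset\Omega\times T^2 .$$

This hypersurface is embedded. The gradient does not vanish below the maximum of $G$. Also $-\nabla G(\mathbf x)$ is an average of lattice vectors $v$ with $h(v)-\langle v,\mathbf x\rangle\le F(\mathbf x)+o(1)$. If $v'=-\sigma\nabla G(\mathbf x)$ were a nonzero lattice vector, sublinearity would give
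$$h(v')-\langle v',\mathbf x\rangle\le\sigma\big(F(\mathbf x)+o(1)\big)<F(\mathbf x),$$
which is impossible.

The symplectic form restricts to $dG\wedge d\sigma$ on $\mathcal H$, and the level curves of $G$ are closed. So $\mathcal H\cong S^1\times\mathcal R$, where $\mathcal R=[\varepsilon,t]\times[0,1-\varepsilon]$ has area greater than $t'$.

Put $u=x-y$. The region $\{u>0,\ y\le t\}$ of $\mathbb C^2$ is the symplectic product of a cylinder with coordinates $(u,\vartheta_1)$ and a disc $D(t)$ with action-angle coordinates $(y,\vartheta_1+\vartheta_2)$. Where $\mathcal H$ meets the wall $\{u=u_0,\ y\le t\}$ we have $G=y$. So there $\mathcal H$ is given by $\vartheta_1=0$ and the subset $\mathcal R\subset D(t)$.

By the coisotropic neighbourhood theorem, the wall and $\mathcal H$ thicken to a symplectic embedding $\Sigma\times\mathcal R\to X_\Omega$. Here $\Sigma$ is a one-holed torus, containing a collar of the circle $u=u_0$ as a nonseparating annulus.

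Now immerse $W=\{\min(x,y)<t'\}$ into $X_\Omega$, treating $u>0$ and $u<0$ symmetrically.

- For $0\le u\le u_0/3$, use the inclusion.
- For $u_0/3\le u\le u_0$, use the suspension of a Hamiltonian isotopy of $D(t)$, parametrized by $u$ and stationary near the endpoints, that moves $D(t')$ into $\mathcal R$. The suspension preserves $u$.
- For $u\ge u_0$, follow the final disc map by $j\times\mathrm{id}$ into $\Sigma\times\mathcal R$, with $j$ from Lemma 2.2.

This immersion is injective on each level set of $u$. By Lemma 2.1, the product of any compact subset of $W$ with $\mathbb C$ embeds into $X_\Omega\times\mathbb C$. On $E(a,1)$ we have $\min(x,y)\le\frac a{a+1}$, which proves the first inequality.

For the limit we use curves as in [CW]. The infimum defining $\mathfrak l$ may be taken over primitive $w$. Given such a $w$, enlarge $\Omega$ slightly to a Delzant polygon whose outer normals include $w$, $(1,0)$ and $(0,1)$. In its toric surface take the rational curve
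$$s\mapsto\left(\frac{P_1}{Q^{w_1}L_1},\frac{P_2}{Q^{w_2}L_2}\right),$$
where the polynomials are general, with $\deg Q=k$, $\deg L_i=1$ and $\deg P_i=kw_i+1$. The map is birational onto its image because it meets some toric divisor exactly once. The curve has $c_1=k(1+w_1+w_2)+4$ and area $kh(w)+O(1)$, where $h$ now refers to the enlarged polygon.

At a smooth point choose coordinates of orders $(1,c_1-1)$. For $a\ge c_1-1$, Proposition 5.1 bounds $s_N(E(a,1),X_\Omega)$ by the area divided by $c_1-1$. Let $k\to\infty$, shrink the enlargement, and optimize over $w$. This proves the limit formula.

For $E(1,b)$ we have $h(w)=\max(w_1,bw_2)$. The ratio defining $\mathfrak l$ is at least $1/2$ when $w_1>w_2$, and at least $b/3$ otherwise, with equality at $(1,0)$ and $(1,1)$. Thus $\mathfrak l=\min(1/2,b/3)$, which gives the upper bound on $c^N_{E(1,b)}$.

For the lower bound, $E(1,b)$ lies in the ball $E(b,b)$. It also lies in $E(1,2)$, which embeds into $P(1+\varepsilon,1+\varepsilon)$ [FM]. For $a\ge\frac{7+3\sqrt5}2$, Theorems A and E of [MS2] then give the lower bounds $\frac{3a}{b(a+1)}$ and $\frac{2a}{a+1}$. ∎
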